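# Periods determine Fano polygons up to mutation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Conjecture C of Akhtar, Coates, Corti, Heuberger, Kasprzyk, Oneto, Petracci, Prince and Tveiten: the classical period of the family of maximally mutable Laurent polynomials on a Fano polygon determines the polygon up to mutation. Their hypothesis on singularity content is unnecessary. The proof rests on a reconstruction theorem for constant terms, valid in every dimension. We also show that their Conjecture B, which predicts an affine-linear mirror map, fails for $\mathbb P(1,1,5)$.

## 1. Introduction

We work over $\mathbb C$. Let $T=(\mathbb C^*)^2$ and $\Omega=\frac{dx}{x}\wedge\frac{dy}{y}$. Write $\operatorname{CT}$ for the constant term. The *classical period* of a Laurent polynomial $f$ is
$$\pi_f(t)=\sum_{d\ge0}\operatorname{CT}(f^d)\,t^d .$$

A *mutation* is a birational self-map of $T$ that has the form $(x,y)\mapsto(x,y(c+x))$, with $c\ne0$, in some monomial coordinates. If $f$ and its pullback are both Laurent polynomials, then they have the same period, and their Newton polygons differ by a combinatorial mutation [ACGK]. Polygons are considered up to $GL_2(\mathbb Z)$.

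Let $P$ be a lattice polygon with $0$ in its interior, and let $E$ be an edge of lattice height $r=r_E$. Monomial coordinates $x,y$ are *adapted to $E$* if the exponent of $y$ equals $-r$ along $E$. In such coordinates we write $f=\sum_j f_{[j]}(x)y^j$.

The polygon is *Fano* if its vertices are primitive. Write the lattice length of $E$ as $mr+\ell$ with $0\le\ell<r$. The edges with $\ell>0$ make up the *basket* of residual singularities. The *singularity content* consists of the basket and the sum of the numbers $m$.

Let $L_P^T$ be the set of $f$ with $\operatorname{Newt}f=P$ and $\operatorname{CT}f=0$ such that, for every edge,
$$(1+x)^{mj}\mid f_{[-j]}\quad(j>0),\qquad f_{[-r]}=x^{e}(1+x)^{mr}(1+x^{\ell}).\tag{1}$$
Here $e\in\mathbb Z$, and the last factor is omitted if $\ell=0$. This is the affine space of maximally mutable Laurent polynomials with $T$-binomial edge coefficients of [ACC] (see Remark 7).

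**Conjecture C** [ACC]. *Let $P,P'$ be Fano polygons with the same singularity content. Suppose there is an affine-linear isomorphism $\varphi:L_P^T\to L_{P'}^T$ with $\pi_{\varphi(f)}=\pi_f$ for all $f$. Then $P'$ is obtained from $P$ by a chain of mutations.*

### Previous results

Conjecture C was proved in [ACC] for the empty basket and for baskets of $\frac13(1,1)$ points. Those proofs use the classification of such polygons by Kasprzyk–Nill–Prince [KNP] and a comparison of periods. As far as we know, the general case has remained open.

Two companion conjectures are relevant. Conjecture A matches mutation classes with deformation classes of del Pezzo surfaces. Corti [Co] sketches a proof of it due to Hacking, and the smooth case is proved in [KNP] and [Lu]. Conjecture B compares classical and quantum periods. It is known for smooth surfaces [ACC], and there are results for surfaces with $\frac13(1,1)$ points; see [OP] and, most recently, [Go].

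### New results

**Theorem 1.** *Let $P,P'$ be any Fano polygons, and let $\varphi:L_P^T\to L_{P'}^T$ be an affine-linear isomorphism with $\pi_{\varphi(f)}=\pi_f$ for all $f$. Then $P$ and $P'$ are mutation equivalent.*

*If the basket of $P$ is nonempty, then a single chain of mutations and automorphisms of the variety $T$ carries every $f\in L_P^T$ to $\varphi(f)$, through Laurent polynomials.*

Theorem 8 extends this to other edge coefficients and to polygons that need not be Fano.

The family cannot be replaced by an arbitrary single member. For example, $x+x^2y^7+x^{-3}y^{-7}$ lies in $L_P^T$ for a triangle with nonempty basket, yet it has the same period as $x+y+x^{-1}y^{-1}$.

The first ingredient of the proof holds in any number $n$ of variables. Let $\Omega=\bigwedge_i dx_i/x_i$ and $F=\mathbb C(x_1,\dots,x_n)$. Given Laurent polynomials $f_0,\dots,f_s$, put $K=\mathbb C(f_0,\dots,f_s)$. Call the tuple *separating* if $F/K$ is finite and, for a nonzero rational $n$-form $\eta$ of $K$, the function $\rho=\Omega/\eta$ satisfies
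$$F=K(\rho),\qquad \rho^k\in K\ \text{ for some }k\ge1 .$$
This does not depend on $\eta$, and it holds whenever $K=F$.

**Theorem 2.** *Let $f_0,\dots,f_s$ and $f'_0,\dots,f'_s$ be Laurent polynomials in $n$ variables, with $0$ in the interiors of $\operatorname{Newt}f_0$ and $\operatorname{Newt}f'_0$. Suppose that*
$$\operatorname{CT}\Big(\prod_i f_i^{k_i}\Big)=\operatorname{CT}\Big(\prod_i (f'_i)^{k_i}\Big)\qquad\text{for all }k_0,\dots,k_s\ge0 .$$

*(a) The two tuples satisfy the same polynomial relations.*

*(b) If both are separating, there is a birational self-map $\Phi$ of $(\mathbb C^*)^n$ with $\Phi^*f'_i=f_i$ for all $i$ and $\Phi^*\Omega=\pm\Omega$.*

The second ingredient is an idea of Tveiten [Tv]. He read mutability of $f$ as the presence of multiple base points of the pencil $\{f=t\}$, and computed the genus of its fibres by resolving them. That genus is $1+\dim L_P^T$. We use this equality in a stronger form: the directions of $L_P^T$, together with the constants, form the canonical system of a fibre. This makes the family separating, so Theorem 2 applies. A theorem of Hacking–Keating then factors $\Phi$ into mutations, as in Lutz's treatment of the empty basket [Lu].

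Our last result is independent of the others.

**Theorem 3.** *Conjecture B of [ACC] fails for $\mathbb P(1,1,n)$ when $n=5$ or $n\ge7$.*

Only the linearity of the mirror map fails in these examples. We make no claim about the version of Conjecture B that allows a polynomial mirror map.

## 2. Proof of Theorem 2

We use the theorem of Duistermaat and van der Kallen [DK]: *if $h$ is a complex Laurent polynomial and $0\in\operatorname{Newt}h$, then $\operatorname{CT}(h^k)\ne0$ for some $k\ge1$.* The idea of recovering an algebra from a trace also underlies the Frobenius structure theorem [KY].

**(a)** Let $A=\mathbb C[f_0,\dots,f_s]$. We claim that
$$h\in A\ \text{ and }\ \operatorname{CT}(hA)=0\quad\Longrightarrow\quad h=0.\tag{2}$$
Indeed, if $h\ne0$, then $\operatorname{Newt}(hf_0^e)=\operatorname{Newt}h+e\operatorname{Newt}f_0$ contains $0$ for large $e$. So $\operatorname{CT}(h^kf_0^{ek})\neq0$ for some $k\ge1$.

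Both tuples define the same functional $\lambda(p)=\operatorname{CT}p(f_0,\dots,f_s)$ on $\mathbb C[z_0,\dots,z_s]$. By (2), the ideal of relations of either tuple is $\{p:\lambda(pq)=0\text{ for all }q\}$. This proves (a).

**(b)** Denote the two Laurent rings by $R,R'$, their fraction fields by $F,F'$, and their invariant forms by $\Omega,\Omega'$. By (a), we may regard $A$ as a subring of both $R$ and $R'$. The two constant-term functionals agree on $A$.

Choose a transcendence basis $u_1,\dots,u_n$ of $K=\operatorname{Frac}A$. Put
$$\eta=du_1\wedge\dots\wedge du_n,\qquad \Omega=\rho\,\eta,\qquad\Omega'=\rho'\eta .$$
Choose $k\ge1$ such that both $\rho^k$ and $\rho'^k$ lie in $K$. The derivations $\partial_i=\partial/\partial u_i$ of $K$ extend uniquely to $F$ and $F'$. The logarithmic derivatives
$$e_i=\frac{\partial_i\rho}{\rho}=\frac{\partial_i(\rho^k)}{k\rho^k},\qquad e_i'=\frac{\partial_i\rho'}{\rho'}$$
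lie in $K$. We show that $e_i=e'_i$.

The ring $KR\subset F$ is a finite-dimensional domain over $K$. It is therefore a field, and equals $F$. Thus every element of $F$ can be multiplied into $R$ by a nonzero element of $A$, and likewise for $F'$. Since $A,R,R'$ are finitely generated algebras, there is $0\ne c\in A$ such that $c\partial_i$ preserves all three and $ce_i,ce_i'\in A$.

A derivation of $R$ has the form $\sum b_jx_j\,\partial/\partial x_j$ with $b_j\in R$. Its divergence with respect to $\Omega$ is $\sum x_j\,\partial b_j/\partial x_j$, which has zero constant term.

For $h\in A$, the derivation $c^2h\,\partial_i$ preserves $R$ and $R'$. Its divergences with respect to $\Omega$ and $\Omega'$ are
$$\partial_i(c^2h)+c^2h\,e_i\qquad\text{and}\qquad \partial_i(c^2h)+c^2h\,e'_i .$$
Both lie in $A$, because $\partial_i(c^2h)=2h\cdot c\partial_ic+c\cdot c\partial_ih$. Both have zero constant term. Subtracting gives
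$$\operatorname{CT}\big(h\,c^2(e_i-e'_i)\big)=0\qquad\text{for all }h\in A .$$
By (2), $e_i=e_i'$.

Hence $\rho^k/\rho'^k\in K$ is killed by every $\partial_i$, and so is constant. Since $F=K(\rho)$ and $F'=K(\rho')$, both are splitting fields of $X^k-\rho^k$ over $K$. So there is a $K$-isomorphism $F'\to F$, and it sends $\rho'$ to a constant multiple of $\rho$. It defines a birational map $\Phi$ with $\Phi^*f_i'=f_i$ and $\Phi^*\Omega'=\gamma\Omega$ for some $\gamma\in\mathbb C^*$.

Every nonempty Zariski open set $V\subset(\mathbb C^*)^n$ contains a compact torus $\{|x_i|=c_i\}$. To see this, take a nonzero polynomial vanishing on the complement of $V$, and choose the $c_i$ so that one vertex monomial dominates. The periods of $\Omega$ on $H_n(V,\mathbb Z)$ therefore form exactly the group $(2\pi i)^n\mathbb Z$. As $\Phi$ identifies two such open sets, $\gamma=\pm1$. ∎

## 3. The pencil of a mutable Laurent polynomial

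Let $P$ be a lattice polygon with $0$ in its interior. Fix a Laurent polynomial $b$ supported on $\partial P$ with $\operatorname{Newt}b=P$. For each edge $E$, fix a factorization in adapted coordinates
$$b_{[-r_E]}=q_E^{\,r_E}\,p_E,\qquad q_E,p_E\in\mathbb C[x^{\pm1}].$$
Let $\ell_E$ be the number of zeros of $p_E$ in $\mathbb C^*$. We assume that:

- these zeros are simple;
- $\ell_E=0$ whenever $r_E=1$;
- $\ell_E>0$ for at least one edge.

The polynomials $p_E$ and $q_E$ may have common zeros.

Let $R_q$ be the ring of Laurent polynomials $h$ such that $q_E^j\mid h_{[-j]}$ for all $E$ and all $j>0$. The associated *admissible family* is
$$\mathcal L=\{f\in R_q:\ f-b\text{ is supported in the interior of }P,\ \operatorname{CT}f=0\}.$$
If $P$ is Fano with nonempty basket, then $L_P^T$ is admissible, with $q_E=(1+x)^m$.

Let $W$ be the space of elements of $R_q$ supported in the interior of $P$. Then $W=\mathbb C\oplus W_0$, where $W_0$ consists of the elements with zero constant term.

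### The surface

The following construction is that of [Tv] and [Lu]. Let $\bar Y$ be a smooth projective toric surface whose fan refines the normal fan of $P$. Let $\bar D=\sum\bar D_i$ be its boundary, with primitive ray generators $n_i$. Put $r_i=-\min_P n_i\ge1$. Write $\bar D_E$ for the component corresponding to an edge $E$. In adapted coordinates its open part is $\{y=0,\ x\ne0\}$.

For each zero $\alpha\in\mathbb C^*$ of $q_E$, of multiplicity $m$, blow up the point $x=\alpha$ of $\bar D_E$ a total of $m$ times, always on the strict transform of $\bar D_E$. Call the result $\nu:Y\to\bar Y$. Let $D=\sum D_i$ be the strict transform of $\bar D$, and put
$$U=Y\setminus D,\qquad \Delta=\sum r_iD_i .$$

After $k$ blow-ups at $\alpha$ there is a chart with coordinates $x$ and $y_k=y/(x-\alpha)^k$. In it, the $k$-th exceptional curve is $\{x=\alpha\}$, and
$$\Omega=\frac{dx}{x}\wedge\frac{dy_k}{y_k},\qquad h=\sum_j h_{[j]}(x)\,(x-\alpha)^{kj}\,y_k^j .$$
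So $h$ is regular along this curve exactly when $(x-\alpha)^{kj}\mid h_{[-j]}$ for all $j>0$. Consequently
$$\operatorname{div}\Omega=-D,\qquad \mathcal O(U)=R_q,\qquad H^0(Y,\Delta-D)=W.\tag{3}$$
Also, $H^0(Y,\Delta)$ consists of the elements of $R_q$ supported in $P$.

**Lemma 4.** *The family $\mathcal L$ is a nonempty affine space with direction space $W_0$. Let $f\in\mathcal L$, and put $C_t=\operatorname{div}(f-t)+\Delta$ for $t\in\mathbb C$.*

*(a) Every $C_t$ meets $D$ transversally at smooth points of $D$, namely at the zeros of $p_E$ on the components $D_E$.*

*(b) For general $t$, the curve $C_t$ is smooth and connected, of genus*
$$g=1+\tfrac12\sum_E\ell_E(r_E-1)\ \ge\ 2 .$$

*(c) For such $t$, the map $\theta\mapsto\operatorname{Res}_{C_t}\dfrac{\theta\,\Omega}{f-t}$ is an isomorphism $W\to H^0(C_t,K_{C_t})$.*

*Proof.* Put $\bar\Delta=\sum r_i\bar D_i$. Then $\nu^*\bar\Delta=\Delta+Z$, where $Z=\sum_Er_E(\nu^*\bar D_E-D_E)$. The divisor $Z$ is effective and has no component in $D$. It cuts out the zeros of $q_E^{r_E}$ on each $D_E$, and meets $D$ nowhere else.

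View $b$ as a section of $\mathcal O(\bar\Delta)$. Its vertex coefficients are nonzero, so its restriction to $\bar D$ vanishes only on the open parts of the $\bar D_E$. There its divisor is that of $q_E^{r_E}p_E$. Identify $D$ with $\bar D$ and divide by the canonical section of $\mathcal O(Z)$. This gives a section $\beta$ of $\mathcal O_D(\Delta)$ whose zeros are exactly the simple zeros of the $p_E$. A section of $\mathcal O_Y(\Delta)$ restricts to $\beta$ if and only if it agrees with $b$ on $\partial P$.

It follows that $\Delta\cdot D_E=\ell_E$, and that $\Delta\cdot D_i=0$ for the other components. As $\Delta$ is effective and supported on $D$, it is nef. It is also big, since $\Delta^2=\sum r_E\ell_E>0$. Kawamata–Viehweg vanishing and Serre duality give
$$H^1(Y,\Delta-D)=0=H^1(Y,-\Delta).$$

The first vanishing lifts $\beta$ to $Y$. Subtracting the constant term gives an element of $\mathcal L$, and the direction space is $W_0$ by definition. Every $f-t$ restricts to $\beta$, which proves (a).

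By (a), $C_t$ is smooth at its points on $D$. For general $t$ it is smooth in $U$, by generic smoothness. It is connected by the second vanishing. Adjunction gives $2g-2=\Delta\cdot(\Delta-D)=\sum\ell_E(r_E-1)$, which is positive by our assumptions. This proves (b).

Finally, $H^0(Y,K_Y)=H^1(Y,K_Y)=0$, since $Y$ is rational. So the residue map $H^0(Y,K_Y+C_t)\to H^0(C_t,K_{C_t})$ is an isomorphism. By (3), its source consists of the forms $\theta\Omega/(f-t)$ with $\theta\in W$. This proves (c). ∎

For maximally mutable polynomials, the genus in (b) is Tveiten's. By (c), $\dim\mathcal L=g-1\ge1$.

**Lemma 5.** *Let $f\in\mathcal L$, and let $\theta_1,\dots,\theta_{g-1}$ be a basis of $W_0$. Then the tuple $(f,\theta_1,\dots,\theta_{g-1})$ is separating.*

*Proof.* Let $K$ be the subfield of $F=\mathbb C(Y)$ that the tuple generates. The function $f$ separates the curves $C_t\cap U$. On a general $C_t$, the map $(1:\theta_1:\dots:\theta_{g-1})$ is the canonical map, by Lemma 4(c). Since $g\ge2$, this map has degree $1$ or $2$ onto its image. Thus $[F:K]\le2$, and we are done if $F=K$.

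Otherwise, let $\iota$ be the nontrivial automorphism of $F/K$. It fixes $f$, so it induces a nontrivial automorphism of the general $C_t$. This automorphism preserves the fibres of the canonical map. It is therefore the hyperelliptic involution, which acts by $-1$ on holomorphic $1$-forms.

Write $\iota^*\Omega=u\Omega$ with $u\in F$. Applying $\iota$ to the nonzero holomorphic form $\operatorname{Res}\,\Omega/(f-t)$ shows that $u=-1$ on the general $C_t$. Hence $u=-1$.

For a nonzero $2$-form $\eta$ of $K$, the function $\rho=\Omega/\eta$ thus satisfies $\iota^*\rho=-\rho$. So $\rho^2\in K$ and $F=K(\rho)$. ∎

### Recovering $U$ from $f$ and $\Omega$

Let $v$ be a divisorial valuation of $\mathbb C(Y)$, that is, a prime divisor on some smooth model. Write $\operatorname{ord}_v\Omega$ for the order of $\Omega$ along it.

Suppose that the centre of $v$ on $Y$ is a point $p$, and let $s,w$ be local coordinates at $p$. The form $d\log s\wedge d\log w$ has order at least $-1$ along every divisor. Since $\operatorname{div}\Omega=-D$, we obtain
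$$\begin{aligned}
\operatorname{ord}_v\Omega&\ge v(s)+v(w)-1\ge1&&\text{if }p\notin D,\\
\operatorname{ord}_v\Omega&\ge v(s)-1\ge0&&\text{if }D=\{w=0\}\text{ near }p.
\end{aligned}\tag{4}$$
In particular, $\operatorname{ord}_v\Omega=-1$ forces $p$ to be a node of $D$.

A *corner blow-up* is the blow-up of a node of $D$, with the reduced preimage of $D$ as the new boundary. It preserves $U$ and the equality $\operatorname{div}\Omega=-D$. Hence (4) remains valid after corner blow-ups.

**Lemma 6.** *Let $f\in\mathcal L$. The prime divisors of $U$ are exactly the divisorial valuations $v$ with $\operatorname{ord}_v\Omega=0$ and $v(f)\ge0$.*

*Proof.* The prime divisors of $U$ satisfy both conditions, and the components of $D$ do not. It remains to consider $v$ with $\operatorname{ord}_v\Omega=0$ whose centre is a point $p$. By (4), $p\in D$.

If $p\notin C_0$, then $1/f$ is a local equation of $\Delta$ at $p$. So $v(f)<0$.

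If $p\in C_0$, then by Lemma 4(a), $p$ is a smooth point of $D$ on a component $D_E$ with $\ell_E>0$. Hence $r_E\ge2$. Let $w$ be a local equation of $D$, and put $s=w^{r_E}f$. This is a local equation of $C_0$, so $s,w$ are local coordinates by transversality. Now (4) gives $v(s)=1$, and therefore $v(f)=1-r_Ev(w)<0$. ∎

**Remark 7.** In [ACC], maximal mutability means that $f$ can be mutated, with factors $1+x$, along every chain of mutations of $P$. For $T$-binomial edge coefficients this is equivalent to (1); compare [CKPT, Propositions 3.7 and 3.9]. We recall why.

Mutating $m$ times at one edge gives the divisibility in (1). Conversely, it suffices to check that (1) survives the mutation $f\mapsto f(x,y(1+x))$ at an edge with $m\ge1$. The row $f_{[j]}$ is multiplied by $(1+x)^j$. So the constant term is unchanged, and (1) holds at the bottom and top faces, with $m$ lowered and raised by one respectively.

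On the open part of any other toric divisor, $x$ or $x^{-1}$ vanishes. After a shear, the mutation is an isomorphism near that open part and restricts to the identity on it. It therefore preserves the edge polynomial and regularity along the exceptional curves above it. These are the remaining conditions in (1).

## 4. Proof of Theorem 1

A *Looijenga pair* $(Y,D)$ is a smooth projective rational surface with a singular nodal anticanonical curve. A *toric model* of it consists of a sequence of corner blow-ups, followed by a birational morphism to a smooth toric pair that is an isomorphism on boundaries. A toric model embeds $T$ as an open subset of $Y\setminus D$. We use the following result.

**Factorization theorem** (Hacking–Keating [HK, Proposition 3.27]; see also [Lu]). *Any two toric models of a Looijenga pair are connected, through toric models of that pair, by toric blow-ups and blow-downs and elementary transformations.*

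Toric blow-ups do not change the embedded torus. An elementary transformation changes it by a mutation [GHK, §3]. So the two tori are joined by a chain of open tori in $Y\setminus D$, in which consecutive charts differ by a mutation, up to automorphisms of the variety $T$. Such an automorphism is an element of $GL_2(\mathbb Z)$ composed with a rescaling of the variables.

**Theorem 8.** *Let $\mathcal L,\mathcal L'$ be admissible families. Let $\varphi:\mathcal L\to\mathcal L'$ be an affine-linear isomorphism with $\pi_{\varphi(f)}=\pi_f$ for all $f$. Then a single chain of mutations and automorphisms of $T$ carries every $f\in\mathcal L$ to $\varphi(f)$, through Laurent polynomials.*

*Proof.* We use primes for the objects attached to $\mathcal L'$.

*Step 1: a birational map.* Choose $f_0\in\mathcal L$ and a basis $f_1,\dots,f_s$ of $W_0$. Write
$$\varphi\Big(f_0+\sum a_if_i\Big)=f_0'+\sum a_if'_i .$$
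Then $f'_0\in\mathcal L'$, and $f'_1,\dots,f'_s$ is a basis of $W'_0$. By hypothesis,
$$\operatorname{CT}\Big(f_0+\sum a_if_i\Big)^d=\operatorname{CT}\Big(f'_0+\sum a_if'_i\Big)^d$$
for all $d$ and $a$. Comparing coefficients of the monomials in $a$ shows that all mixed constant terms agree.

Both tuples are separating, by Lemma 5. Theorem 2 gives a birational map $\Phi:Y\dashrightarrow Y'$ with $\Phi^*\Omega'=\pm\Omega$ and $\Phi^*\varphi(f)=f$ for all $f\in\mathcal L$. We identify the two function fields by $\Phi$.

*Step 2: the pairs agree up to corner blow-ups.* By Lemma 6, applied to $f_0=f_0'$, the surfaces $U$ and $U'$ have the same prime divisors.

Resolve $\Phi$ by successively blowing up points of indeterminacy. We claim that each step is a corner blow-up. Suppose this holds so far, so that the complement of the boundary is still $U$. Let $p$ be a point of indeterminacy. By Zariski's main theorem, $p$ is the centre of some prime divisor $G$ of $Y'$. Then $G$ is not a divisor of $U$, so it is not a divisor of $U'$. Thus $G\subset D'$ and $\operatorname{ord}_G\Omega=-1$. By (4), $p$ is a node of the boundary, as claimed.

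We obtain a pair $(\tilde Y,\tilde D)$ with $\tilde Y\setminus\tilde D=U$, and a birational morphism $\tilde Y\to Y'$. This morphism is a composite of point blow-ups. A curve that it contracts is not a divisor of $U'$. So it lies in $\tilde D$, and $\Omega$ has order $-1$ along it. By (4) and induction, all these blow-ups are corner blow-ups of $(Y',D')$. In particular, $U=U'$.

*Step 3: factorization.* Corner blow-ups commute with blow-ups at smooth points of the boundary. So $\nu$ and $\nu'$ induce two toric models of $(\tilde Y,\tilde D)$. By the factorization theorem, their tori are joined by a chain of open tori in $U$, related by mutations and automorphisms.

Every $f\in\mathcal L$ is regular on $U$, so it is a Laurent polynomial on each torus of the chain. On the first it is $f$, and on the last it is $\varphi(f)$. ∎

**Proof of Theorem 1.** If the basket of $P$ is empty, then $L_P^T$ is a single point [CKPT, Proposition 3.7]. Otherwise $L_P^T$ is an admissible family, and it has positive dimension by Lemma 4. So the baskets of $P$ and $P'$ are both empty or both nonempty.

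If they are nonempty, apply Theorem 8 and take Newton polygons along the chain.

The empty case is the known one from [ACC]. There are ten mutation classes [KNP], and the period of the unique $f\in L_P^T$ is an invariant of the class. The ten values of $(\operatorname{CT}f^2,\operatorname{CT}f^3)$ are
$$(0,6),\ (4,0),\ (2,6),\ (4,6),\ (6,12),\ (10,30),$$
$$(20,96),\ (54,492),\ (276,6816),\ (10260,2021280).$$
They are distinct, so $P$ and $P'$ lie in the same class. ∎

## 5. Proof of Theorem 3

Let $X$ be a generic $\mathbb Q$-Gorenstein deformation of the toric surface given by the spanning fan of $P$. Let $H_X^{ts}$ be the span of its twisted sectors of age less than $1$.

The quantum period $G(\tau,t)=\sum c_d(\tau)t^d$, for $\tau\in H_X^{ts}$, is the coefficient of the unit class in Givental's function $J(\tau,z)$ at $z=1$. Here a curve class $\beta$ is weighted by $t^{-K_X\cdot\beta}$, and an insertion by $t^{1-\text{age}}$. Put $\widehat G=\sum d!\,c_dt^d$. Conjecture B asserts that there is an *affine-linear* isomorphism $\varphi:L_P^T\to H_X^{ts}$ with $\widehat G(\varphi(f),t)=\pi_f(t)$.

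Let $n\ge5$ and $P=\operatorname{conv}\{(1,0),(0,1),(-1,-n)\}$. Two edges have length and height $1$. The third has length $\gcd(2,n)$ and the larger height $n/\gcd(2,n)$. So the only singularity of $\mathbb P(1,1,n)$ is $\mathbb Q$-Gorenstein rigid, and by deformation invariance we may compute with $X=\mathbb P(1,1,n)$. By (1), $L_P^T$ consists of the polynomials
$$f_a=x+y+x^{-1}y^{-n}+\sum_{1\le j<n/2}a_jy^{-j}.$$
The coefficient of $t^2$ in $\pi_{f_a}$ is $2a_1$. It therefore suffices to show that the coefficient of $t^2$ in $\widehat G$ is not an affine function of $\tau$.

Let $H=c_1(\mathcal O(1))$. For $0\le j<n$, let $\mathbf 1_j$ be the unit of the sector of age $2j/n$. For $l\ge0$ and a tuple $k=(k_j)_{1\le j<n/2}$ of nonnegative integers, put
$$|k|=\sum k_j,\qquad \sigma=\frac1n\sum jk_j,\qquad e=\frac ln-\sigma .$$
Write $\langle\cdot\rangle$ for the fractional part. The extended $I$-function is
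$$I=z\sum_{l,k}\frac{Q^la^k}{z^{|k|}k!}\cdot
\frac{\prod_{\langle b\rangle=\langle e\rangle,\ b\le0}(H+bz)^2}{\prod_{\langle b\rangle=\langle e\rangle,\ b\le e}(H+bz)^2}\cdot
\frac{\mathbf 1_{n\langle-e\rangle}}{\prod_{b=1}^{l}(nH+bz)} .$$
The mirror theorem for toric stacks [CCIT1, Theorem 31] implies that if $I=z+\tau+O(z^{-1})$, then $I=J(\tau,z)$. The case $n=3$ is written out in [CCIT2, §3.3].

The series $I$ is homogeneous of degree $1$ for the grading
$$\deg z=\deg H=1,\qquad\deg\mathbf 1_j=\tfrac{2j}n,\qquad\deg a_j=1-\tfrac{2j}n,\qquad\deg Q=\tfrac{n+2}n .$$
Since $\deg Q>1$, the terms with $l>0$ are $O(z^{-1})$.

Now let $l=0$ and $k\ne0$. Then $|k|>2\sigma$, and the middle factor is a product of $\lfloor\sigma\rfloor$ squares. So the power of $z$ is at most $1-|k|+2\lfloor\sigma\rfloor\le0$. If $\sigma\in\mathbb Z$, one of the squares is $H^2$, and the power is negative. A term in $z^0$ therefore requires $\sigma\notin\mathbb Z$ and $|k|=2\lfloor\sigma\rfloor+1$. These conditions force $0<\langle\sigma\rangle<\frac12$. Hence
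$$I=z+\sum_{1\le j<n/2}\tau_j(a)\mathbf 1_j+O(z^{-1}),$$
where $\tau_j-a_j$ contains only monomials with $|k|$ odd and at least $3$.

For $|k|=3$ and $\lfloor\sigma\rfloor=1$, the coefficient of $a^k$ is $\langle\sigma\rangle^2/k!$. Thus
$$\tau_1=a_1+\frac{S(a)}{6n^2}+O(a^5),\qquad S(a)=\sum_{\substack{j_1+j_2+j_3=n+1\\ 1\le j_i<n/2}}a_{j_1}a_{j_2}a_{j_3}.$$
The map $a\mapsto\tau$ is homogeneous for positive weights, and its linear part is the identity. So it is a polynomial automorphism.

The unit class occurs in $I$ exactly in the terms with $e\in\mathbb Z_{\ge0}$. Therefore
$$G(\tau(a),t)=\sum_{e\in\mathbb Z_{\ge0}}\ \sum_k\frac{a^k\,t^{\,l+2e+|k|}}{k!\;l!\;(e!)^2}=\operatorname{CT}\exp(tf_a),\qquad l=ne+\sum jk_j .$$
So $\widehat G(\tau(a),t)=\pi_{f_a}(t)$, and the coefficient of $t^2$ in $\widehat G(\tau,t)$ is
$$2a_1=2\tau_1-\frac{S(\tau)}{3n^2}+O(\tau^5).$$
For $n=5$ this is exactly $2\tau_1-\tau_2^3/75$.

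The cubic $S$ is nonzero precisely when $3\lfloor\frac{n-1}2\rfloor\ge n+1$, that is, when $n=5$ or $n\ge7$. In these cases the coefficient of $t^2$ is not affine in $\tau$. ∎
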